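\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[authoryear]{natbib}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lm}{Lemma}
\newtheorem{ex}{Example}
\newtheorem{coro}{Corollary}

\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Mn}{M$^\natural$}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ALG}{\mathrm{ALG}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator*{\argmax}{arg\,max}

\title{Properties of Randomized Tie-Breaking and\\ Their Applications to Online Allocation with Gross Substitutes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In online allocation, requests arrive in an adversarial order, and each must immediately be served by one of its options. The greedy algorithm obtains half of the optimum for every monotone submodular objective. For objectives with the gross substitutes property, a better ratio has been known for special cases, such as edge-weighted bipartite matching, and for fractional relaxations. This paper shows that $1/2$ can be beaten for the whole class.
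First, we give a polynomial-time $0.50001$-competitive algorithm for every monotone \emph{\Mn-concave} objective. This covers online welfare maximization with arbitrary gross substitutes buyers.
Second, we give a $0.508$-competitive algorithm for integral \emph{online matroid intersection}. It is the greedy algorithm with a tie-breaking rule that uses one random bit per request.
Both proofs can be phrased in terms of a choice correspondence and its consistent tie-breakings. When these satisfy \emph{path-independence} and the \emph{law of aggregate demand}, changing one random decision has only a limited effect on later requests. An isoperimetric inequality turns this limitation into a gain over $1/2$.
\end{abstract}

\section{Introduction}
Many markets allocate resources while demand is still arriving. A platform assigns each impression to an advertiser as soon as it appears, and a school with rolling admissions answers applicants before it has seen all of them. In a standard model of such markets, requests arrive one at a time, each with a finite set of options. One option must be selected on arrival, and the goal is to maximize a set function of the selected options. If this function is monotone and submodular, the greedy algorithm obtains half of the offline optimum \citep{FNW78,LLN06}. No polynomial-time algorithm guarantees more unless $\mathrm{NP}=\mathrm{RP}$, even for welfare maximization with coverage valuations \citep{KPV13}.

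The objectives used in market design usually have more structure. Unit demand, quotas, reserves, and matroid constraints all lead to the \emph{gross substitutes} condition of \citet{KC82}, which is equivalent to \emph{\Mn-concavity} \citep{FY03}. The ratio $1/2$ has been beaten for several subclasses, including bipartite matching \citep{KVV90}, edge-weighted matching with free disposal \citep{FHTZ22}, and buyers with matroid rank valuations \citep{HJPSZ24}. This raises the question of whether it can be beaten under gross substitutes in general. To our knowledge, the question was open even when the objective is the rank function of one matroid on the options. This case is known as \emph{online matroid intersection}.

We answer the question affirmatively. We state our tools in the framework of \citet{BIK25}, who analyze choice with ties by considering all consistent tie-breakings at once. For \Mn-concave utilities, every such tie-breaking satisfies \emph{path-independence (PI)} and the \emph{law of aggregate demand (LAD)}. Removing one student from a school therefore starts a single chain of replacements. They use this fact offline, to improve stable matchings. We use a similar fact to compare two runs of an online algorithm that differ in one random decision. The analysis has three ingredients.

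First, PI yields a bound on the joint value of two solutions in terms of the marginal values they leave for the optimal options (Lemma~\ref{lm:PI}). Our algorithms randomize between two candidates per request, chosen so that the candidates together have a large value. If the ratio is close to $1/2$, the bound forces the marginal values of the optimal options to fluctuate.

Second, LAD says that one new element cannot displace two others. Consequently, if one changed decision alters the marginal value of an option, then in one of the two runs the usual analysis of the greedy algorithm has slack at that request (Lemmas~\ref{lm:swap} and~\ref{lm:chain}).

Third, an isoperimetric inequality on the cube of random decisions shows that large fluctuations require large slack, provided that each decision has a bounded total effect (Proposition~\ref{prop:iso}).

Combining these ingredients, we obtain a $0.50001$-competitive algorithm for all monotone \Mn-concave objectives (Theorem~\ref{thm:main}) and a $0.508$-competitive algorithm for online matroid intersection (Theorem~\ref{thm:matroid}). These constants are small. We settle whether $1/2$ is optimal, but we do not determine the optimal ratio.

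\subsection{Related Work}
\citet{KVV90} proved that $1-1/e$ is the optimal ratio for online bipartite matching. They also observed that deterministic algorithms and uniformly random tie-breaking do not beat $1/2$ asymptotically. Both upper bounds carry over to our problems. The ratio $1-1/e$ extends to vertex weights \citep{AGKM11}, and to edge weights with free disposal and large capacities \citep{FKMMP09}. For unit capacities, \citet{FHTZ22} obtained $0.5086$ by online correlated selection, and \citet{BC21} obtained $0.5368$. We borrow from \citet{FHTZ22} the scheme of randomizing between two candidates. Their analysis tracks each offline vertex separately, which has no counterpart for a general objective. We do not improve the constants in these special cases.

The closest work is that of \citet{HJPSZ24}. They obtained $1-1/e$ for the fractional version of online matroid intersection, and more generally for submodular assignment problems that are fractional or have small bids. They also obtained $1-1/e$ integrally for buyers with matroid rank valuations. In that case the options of a request belong to different summands of the matroid. Our results need no fractional, small-bids, or separability assumption.

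When the arrival order is random, $1/2$ can be beaten for matroid intersection \citep{GS17} and for submodular objectives \citep{KMZ18,BFFG20}. Our arrival order is adversarial. This account of earlier work rests on the papers cited here; we have not been able to check it against preprints from 2026.

Finally, several of our tools are known in substance. Lemma~\ref{lm:PI} also follows from the multiple exchange property of \citet{M18}, and its proof uses the submodularity of the indirect utility \citep{AM02}. Lemma~\ref{lm:LAD} is the triple condition for gross substitutes \citep{RGP02,LLN06}. Proposition~\ref{prop:iso} is a variant of the inequalities of \citet{Mar74} and \citet{Tal93}. The constant $\pi/2$ is that of \citet{BL08}, and the idea of charging each edge of the cube to its endpoints appears in \citet{KMS18}. We prove all three statements in the form we need.

\subsection{Organization of the Paper}
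Section~\ref{sec:prelim} collects definitions. Section~\ref{sec:properties} develops the consequences of PI and LAD and states the isoperimetric inequality. Section~\ref{sec:online} presents the model, the algorithms, and the proofs of the main results. Section~\ref{sec:app} gives applications, and Section~\ref{sec:conclusion} lists open questions.

\section{Preliminaries}\label{sec:prelim}
Let $E$ be a finite set. We write $X+e$ for $X\cup\{e\}$ and $X-e$ for $X\setminus\{e\}$; adding or removing $\emptyset$ leaves a set unchanged. For $p\colon E\to\R$, let $p(X)=\sum_{e\in X}p(e)$. For a set function $f$, let $f(Y\mid X)=f(X\cup Y)-f(X)$ and $f(e\mid X)=f(\{e\}\mid X)$.

\subsection{Matroids and \Mn-Concave Functions}
A function $u\colon 2^E\to\R\cup\{-\infty\}$ with $u(\emptyset)=0$ is \emph{\Mn-concave} if, for all $X,Y\subseteq E$ and $e\in X\setminus Y$, some $e'\in(Y\setminus X)\cup\{\emptyset\}$ satisfies
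\[
u(X)+u(Y)\le u(X-e+e')+u(Y+e-e').
\]
Such functions are submodular, and the rank function $r$ of a matroid is an example \citep{M03}. We write $\cl$ for the closure operator of a matroid.

Let $f$ be finite-valued and \Mn-concave. By the definition, for every $K\subseteq E$ and every price vector $p$, the function $Y\mapsto f(Y\mid K)-p(Y)$ is \Mn-concave on the subsets of $E\setminus K$. Moreover, submodularity and the identity $f(Y\mid X)=f(e\mid X)+f(Y\mid X+e)$ give, for monotone $f$,
\begin{equation}\label{eq:sub}
0\le f(e\mid X)-f(e\mid X')\le f(Y\mid X)-f(Y\mid X')\qquad(X\subseteq X',\ e\in Y).
\end{equation}

\subsection{Properties of Choice Correspondences}
A \emph{choice function} $C$ selects a subset $C(X)\subseteq X$ from each $X\subseteq E$. It is \emph{PI} if $C(X\cup Y)=C(C(X)\cup Y)$ for all $X,Y$. This is equivalent to the following two conditions together \citep{AM81}:
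\begin{itemize}
\item \emph{Substitutability:} $C(X')\cap X\subseteq C(X)$ whenever $X\subseteq X'$.
\item \emph{Irrelevance of rejected contracts (IRC):} $C(X)=C(X')$ whenever $C(X')\subseteq X\subseteq X'$.
\end{itemize}
It satisfies \emph{LAD} if $|C(X)|\le|C(X')|$ whenever $X\subseteq X'$.

A utility function $u$ defines the \emph{choice correspondence} $\C(X)=\argmax\{u(Y):Y\subseteq X\}$. A weight $w\colon E\to\R$ is \emph{unique maximizing (UM)} if distinct subsets have distinct weights. The \emph{consistent tie-breaking} $C^w$ selects from $\C(X)$ the member of largest weight.

\begin{thm}[{\citealp[Theorem~5 and the discussion following it]{BIK25}}]\label{thm:BIK}
If $u$ is \Mn-concave, then $C^w$ satisfies PI and LAD for every UM weight $w$.
\end{thm}

\section{Properties of Tie-Breaking}\label{sec:properties}
Throughout this section, $f\colon2^E\to\R$ is monotone and \Mn-concave.

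\subsection{PI and Marginal Values}
The first lemma bounds the value of the union of two solutions $X$ and $X'$. An element of $O$ contributes to the bound only if it is valuable to at least one of them.

\begin{lm}\label{lm:PI}
For all $X,X',O\subseteq E$,
\[
f(X\cup X')+f(O)\le f(X)+f(X')+\sum_{o\in O}\max\{f(o\mid X),\,f(o\mid X')\}.
\]
\end{lm}
\begin{proof}
We first show that $V(Y)=\max\{u(Y'):Y'\subseteq Y\}$ is submodular for every \Mn-concave $u$. Otherwise, there are $Y\subseteq Y'$, $e\notin Y'$, and $\theta$ with $V(e\mid Y')>\theta>V(e\mid Y)\ge0$. Charge the price $\theta$ for $e$. Then every optimal subset of $Y'+e$ contains $e$, whereas no optimal subset of $Y+e$ does. Hence every tie-breaking violates substitutability, contradicting Theorem~\ref{thm:BIK}.

Let $K=O\cap(X\cup X')$ and $N=O\setminus K$. Set $p(o)=\max\{f(o\mid X),f(o\mid X')\}$ for $o\in N$, and $p=0$ elsewhere. Apply the above to $u(Y)=f(Y\mid K)-p(Y)$ and the sets
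\[
Y_1=(X\setminus K)\cup N,\qquad Y_2=(X'\setminus K)\cup N.
\]
For $Y\subseteq Y_1$, monotonicity and submodularity give $f(Y\mid K)\le f(X\mid K)+p(Y)$. Thus $V(Y_1)\le f(X\mid K)$, and likewise $V(Y_2)\le f(X'\mid K)$. We also have
\[
V(Y_1\cup Y_2)\ge f(X\cup X'\mid K),\qquad V(Y_1\cap Y_2)\ge f(O\mid K)-p(N).
\]
The submodularity of $V$ now yields
\[
f(X\cup X')+f(O)\le f(X\cup K)+f(X'\cup K)+p(N).
\]
Finally, $f(X\cup K)+f(X'\cup K)\le f(X)+f(X')+\sum_{o\in K}\bigl(f(o\mid X)+f(o\mid X')\bigr)$. For each $o\in K$, one of the two marginal values is zero, so their sum equals their maximum.
\end{proof}

Submodularity alone is not enough for this lemma.

\begin{ex}
Let $f$ be the coverage function in which $x,x',o,o'$ cover $\{1,2\}$, $\{3,4\}$, $\{1,3\}$, $\{2,4\}$, respectively. For $X=\{x\}$, $X'=\{x'\}$, and $O=\{o,o'\}$, the left-hand side in Lemma~\ref{lm:PI} is $8$ and the right-hand side is $6$.
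\end{ex}

\subsection{LAD and Single Replacements}
The next lemma expresses, in terms of marginal values, that one element cannot displace two.

\begin{lm}\label{lm:LAD}
For $X\subseteq E$ and distinct $a,b,g\notin X$, we have $f(a\mid X+g)\ge f(a\mid X+b)$ or $f(b\mid X+g)\ge f(b\mid X+a)$.
\end{lm}
\begin{proof}
Suppose that both inequalities fail. Choose prices with $p(g)=-1$,
\[
f(a\mid X+g)<p(a)<f(a\mid X+b),\qquad f(b\mid X+g)<p(b)<f(b\mid X+a),
\]
and consider $u(Y)=f(Y\mid X)-p(Y)$. By submodularity, the only optimal subset of $\{a,b\}$ is $\{a,b\}$. Every optimal subset of $\{a,b,g\}$ contains $g$, and therefore contains neither $a$ nor $b$. This violates LAD, contradicting Theorem~\ref{thm:BIK}.
\end{proof}

For two elements $a$ and $b$, possibly equal, define the \emph{slack}
\[
D(a,b\mid Y)=2\max\{f(a\mid Y),f(b\mid Y)\}-f(\{a,b\}\mid Y).
\]
It is the sum of the two nonnegative quantities $|f(a\mid Y)-f(b\mid Y)|$ and
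\[
J(Y)=f(a\mid Y)+f(b\mid Y)-f(\{a,b\}\mid Y).
\]
Thus, the slack vanishes only if $a$ and $b$ are equally valuable and do not interfere with each other. We show that a single replacement cannot change a marginal value unless slack is present.

\begin{lm}\label{lm:swap}
Let $Y=X+g$ and $Y'=X+g'$, and let $a,b\notin Y\cup Y'$. Then
\[
|f(b\mid Y)-f(b\mid Y')|\le D(a,b\mid Y)+D(a,b\mid Y').
\]
\end{lm}
\begin{proof}
If $a=b$, then $D(a,b\mid\cdot)=f(b\mid\cdot)$ and the claim is clear. Let $a\ne b$. By symmetry, we may assume $f(b\mid Y)>f(b\mid Y')$. Then $Y'\not\subseteq Y$, so $g'\notin X$. By Lemma~\ref{lm:LAD} applied to $a,b,g'$, we can write $\{a,b\}=\{c,c'\}$ so that
\[
f(c\mid Y')\ge f(c\mid X+c')\ge f(c\mid Y+c')=f(c\mid Y)-J(Y).
\]
If $c=b$, the claim follows. If $c=a$, then
\[
f(b\mid Y)-f(b\mid Y')\le|f(b\mid Y)-f(a\mid Y)|+J(Y)+|f(a\mid Y')-f(b\mid Y')|,
\]
which is at most $D(a,b\mid Y)+D(a,b\mid Y')$.
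\end{proof}

\subsection{Random Tie-Breaking}
Let $\omega$ be uniform on $\{-1,1\}^n$, and let $\omega^j$ denote $\omega$ with the $j$th coordinate reversed. The following proposition passes from single changes to global fluctuations. Its proof is in Appendix~\ref{app:iso}.

\begin{prop}\label{prop:iso}
Let $\varphi_t\colon\{-1,1\}^n\to\R$ and $D_t\colon\{-1,1\}^n\to[0,\infty)$ be given for $t$ in a finite set $T$. Suppose that $|\varphi_t(\omega)-\varphi_t(\omega^j)|\le D_t(\omega)+D_t(\omega^j)$ for all $t$, $j$, and $\omega$. Then
\[
\sum_{t\in T}\E\,|\varphi_t-\E\varphi_t|\le\frac{\pi}{2}\sqrt{L\sum_{t\in T}\E D_t},
\qquad\text{where}\quad
L=\frac12\sum_{j=1}^n\sum_{t\in T}\E\,|\varphi_t(\omega)-\varphi_t(\omega^j)|.
\]
\end{prop}

We will also compare a run with its \emph{mirror run}, in which $\omega$ is replaced by $-\omega$. A bar denotes a quantity of the mirror run. Since $\varphi$ and $\bar\varphi$ have the same distribution,
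\begin{equation}\label{eq:mirror}
\E\max\{\varphi,\bar\varphi\}=\E\varphi+\tfrac12\E|\varphi-\bar\varphi|\le\E\varphi+\E|\varphi-\E\varphi|.
\end{equation}

\section{Online Allocation}\label{sec:online}

\subsection{Online Model}
An instance consists of a partition of $E$ into nonempty sets $P_1,\dots,P_n$ and a monotone \Mn-concave function $f\colon2^E\to\R$ with $f(\emptyset)=0$. It is fixed before the algorithm makes any random decision. At time $t$, the set $P_t$ of options of request $t$ is revealed. The algorithm may evaluate $f$ on subsets of $P_1\cup\dots\cup P_t$, and it must irrevocably select some $a_t\in P_t$. It does not know $n$. Let $A_t=\{a_1,\dots,a_t\}$ and $A=A_n$, and define
\[
\ALG=\E f(A),\qquad \OPT=\max\{f(\{o_1,\dots,o_n\}):o_t\in P_t\text{ for all }t\}.
\]
The algorithm is \emph{$c$-competitive} if $\ALG\ge c\cdot\OPT$ on every instance.

In \emph{online matroid intersection}, $f$ is the rank function $r$ of a matroid. Here the algorithm may leave a request unserved, and the set $A_t$ of selected options must remain independent.

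\begin{ex}
Let $P_1=\{a,b\}$ and $P_2=\{c\}$, where $a$ and $c$ are parallel and $\{b,c\}$ is independent. The two options of the first request are tied. Selecting $a$ gives value $1$, while $\OPT=2$. As the roles of $a$ and $b$ can be exchanged, no deterministic algorithm beats $1/2$.
\end{ex}

\subsection{Main Results}
\begin{thm}\label{thm:main}
There is a randomized polynomial-time $0.50001$-competitive algorithm for online allocation with a monotone \Mn-concave objective.
\end{thm}

\begin{thm}\label{thm:matroid}
There is a randomized polynomial-time $0.508$-competitive algorithm for online matroid intersection that uses one random bit per request.
\end{thm}

Both algorithms name two \emph{candidates} $x_t,y_t\in P_t$, possibly equal, at time $t$. The candidates depend on the requests seen so far, but not on the outcomes of the coins. A fair coin $\omega_t$ then determines $b_t$, which is $x_t$ if $\omega_t=1$ and $y_t$ otherwise. We write
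\[
Z_t=\{x_1,y_1,\dots,x_t,y_t\},\qquad B_t=\{b_1,\dots,b_t\},\qquad Z=Z_n,\qquad B=B_n.
\]
Note that $B\cup\bar B=Z$.

\paragraph{Algorithm 1 (matroids).} At time $t$:
\begin{enumerate}
\item Choose $x_t,y_t\in P_t$ to maximize $r(\{x_t,y_t\}\mid Z_{t-1})$, and draw $b_t$.
\item Order $P_t$ by placing $b_t$ first and the other options in a fixed order.
\item Select the first option outside $\cl(A_{t-1})$, if there is one.
\end{enumerate}

\paragraph{Algorithm 2 (\Mn-concave objectives).} Let $\eta=0.007$ and $\lambda=\eta/(44(1-\eta^2))$. At time $t$:
\begin{enumerate}
\item For $e\in P_t$, let $m_t(e)=\E f(e\mid A_{t-1})$, the expectation being over the algorithm's earlier coins.
\item Choose $x_t,y_t\in P_t$ to maximize the \emph{score}
$\frac12\bigl(m_t(x_t)+m_t(y_t)\bigr)+\lambda f(\{x_t,y_t\}\mid Z_{t-1})$, and draw $b_t$.
\item Draw an independent bit $\xi_t$ with $\Pr[\xi_t=1]=\eta$. If $\xi_t=0$, select $a_t=b_t$. If $\xi_t=1$, select an option that maximizes $f(e\mid A_{t-1})$ over $e\in P_t$.
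\end{enumerate}

Ties not resolved by these rules are broken in a fixed manner. The second term of the score breaks near-ties in favor of options that differ from the earlier candidates. The numbers $m_t(e)$ are determined by the requests seen so far, and Appendix~\ref{app:poly} shows that polynomially many samples estimate them well enough. We begin with Theorem~\ref{thm:matroid}, whose proof shows the argument in its simplest form.

\subsection{Proof of Theorem~\ref{thm:matroid}}
Fix an optimal independent set $\{o_t:t\in T\}$ with $o_t\in P_t$, so that $|T|=\OPT$. Let $\rho_t=r(P_t\mid A_{t-1})$, and let $S_t\in\{0,1\}$ indicate that request $t$ is served. Thus, $S_t=1$ if and only if $\rho_t\ge1$. The next lemma is an online counterpart of the replacement chain in \citet[proof of Lemma~8]{BIK25}.

\begin{lm}\label{lm:chain}
Fix $\omega$ and $j$. At most $S_j(\omega)$ requests $t$ satisfy $S_t(\omega)=1$ and $S_t(\omega^j)=0$, and any such request has $\rho_t(\omega)=1$.
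\end{lm}
\begin{proof}
Such a request has $t>j$. Let $F_t$ and $F'_t$ be the closures of $A_t$ under $\omega$ and $\omega^j$. Consider also the \emph{short run}, which uses the same orders but skips request $j$, and let $F^-_t$ be its closure at time $t$. The short run is the same for $\omega$ and $\omega^j$.

We claim that $F^-_t\subseteq F_t$ for $t\ge j$, and that the \emph{gap} $r(F_t)-r(F^-_t)$ is nonincreasing. At time $j$, the inclusion holds and the gap is $S_j(\omega)\le1$. Let $t>j$. Both runs break the ties of request $t$ by the same order, and the resulting choice function satisfies IRC. There are three cases.
\begin{itemize}
\item The short run selects nothing. Then $P_t\subseteq F^-_{t-1}\subseteq F_{t-1}$, so neither closure changes.
\item The short run selects $e\notin F_{t-1}$. The full run has fewer available options, and $e$ is among them. By IRC, it also selects $e$, so the inclusion and the gap are preserved.
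\item The short run selects $e\in F_{t-1}$. Then the gap was $1$ and $F^-_t=F_{t-1}\subseteq F_t$. The new gap is $S_t(\omega)$.
\end{itemize}
This proves the claim. The same holds for $F'_t$, whose initial gap is $S_j(\omega^j)=S_j(\omega)$.

Now suppose that $S_t(\omega)=1$ and $S_t(\omega^j)=0$. Since $P_t\not\subseteq F_{t-1}$, the short run serves $t$. Hence the gap of the run $\omega^j$ decreases at time $t$, which happens at most $S_j(\omega)$ times. Moreover, $P_t\subseteq F'_{t-1}$ gives
\[
1\le\rho_t(\omega)\le r(P_t\mid F^-_{t-1})\le r(F'_{t-1})-r(F^-_{t-1})\le1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matroid}]
If $\rho_t\le1$, then $P_t\subseteq\cl(A_t)$. As the elements $o_t$ are independent, at most $|A|$ indices $t\in T$ have $\rho_t\le1$. Also, at most $|A|$ indices have $\rho_t\ge1$. Adding these bounds and taking expectations,
\[
\sum_{t\in T}\Pr[\rho_t=1]\le2\ALG-\OPT.
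\]
By Lemma~\ref{lm:chain}, Proposition~\ref{prop:iso} applies with $\varphi_t=S_t$ and with $D_t$ the indicator of $\rho_t=1$. The same lemma gives
\[
L=\sum_j\sum_{t\in T}\Pr[S_t(\omega)=1,\ S_t(\omega^j)=0]\le\sum_j\E S_j=\ALG.
\]
Therefore,
\begin{equation}\label{eq:matM}
\sum_{t\in T}\E|S_t-\E S_t|\le\frac\pi2\sqrt{\ALG\,(2\ALG-\OPT)}.
\end{equation}

Next, we bound $r(Z)$ from below. At most $r(Z)/2$ requests have $r(\{x_t,y_t\}\mid Z_{t-1})=2$. Every other request satisfies $P_t\subseteq\cl(Z)$, so at most $r(Z)$ of them belong to $T$. Hence $r(Z)\ge\frac23\OPT$.

We always have $b_t\in\cl(A_t)$, so $Z\subseteq\cl(A\cup\bar A)$. Apply Lemma~\ref{lm:PI} to $A$, $\bar A$, and the optimal set. Using $r(o_t\mid A)\le S_t$, \eqref{eq:mirror}, and \eqref{eq:matM}, we obtain
\[
\tfrac53\OPT\le r(Z)+\OPT\le2\ALG+\sum_{t\in T}\E\max\{S_t,\bar S_t\}\le3\ALG+\frac\pi2\sqrt{\ALG\,(2\ALG-\OPT)}.
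\]
Suppose that $\OPT>0$ and put $c=\ALG/\OPT\ge1/2$. Then $\frac53\le3c+\frac\pi2\sqrt{c(2c-1)}$. The right-hand side is increasing in $c$, and it is less than $1.666$ at $c=0.508$. Hence $c>0.508$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
For a general objective, the effect of one coin on the selected set may spread, so Lemma~\ref{lm:chain} is not available. We therefore measure fluctuations on the sets $B_t$, which consist of independent choices, and show that $A_t$ is close to $B_t$ in value.

We may assume $\OPT=1$. Fix an optimal solution $O=\{o_1,\dots,o_n\}$ with $o_t\in P_t$, and let $O_t=\{o_1,\dots,o_t\}$. Let $G_t=\max_{e\in P_t}f(e\mid A_{t-1})$, and define
\[
\mu=\sum_t\E f(b_t\mid A_{t-1}),\qquad \nu=\sum_t\E f(o_t\mid A_{t-1}),\qquad\gamma=\sum_t\E G_t.
\]
The bit $\xi_t$ is independent of $(A_{t-1},b_t)$, and $f(O)\le f(A)+\sum_tf(o_t\mid A_{t-1})$. Hence
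\begin{equation}\label{eq:basic}
\ALG=(1-\eta)\mu+\eta\gamma\qquad\text{and}\qquad\nu\ge1-\ALG.
\end{equation}
We will see that the choice of candidates gives a gain when $f(Z)$ is small, and that the greedy steps give a gain when $f(Z)$ is large.

\subsubsection{The Gain from the Candidates}
\begin{lm}\label{lm:cand}
$\mu-\nu\ge\lambda\,(2-3f(Z))$.
\end{lm}
\begin{proof}
For $e\in\{x_t,y_t\}$, submodularity gives $f(\{e,o_t\}\mid Z_{t-1})\ge f(e\mid Z_{t-1})+f(o_t\mid Z)$. Thus,
\[
f(\{x_t,o_t\}\mid Z_{t-1})+f(\{y_t,o_t\}\mid Z_{t-1})\ge f(\{x_t,y_t\}\mid Z_{t-1})+2f(o_t\mid Z).
\]
Twice the score of $(x_t,y_t)$ is at least the sum of the scores of $(x_t,o_t)$ and $(y_t,o_t)$. Combining the two inequalities,
\begin{equation}\label{eq:score}
\tfrac12\bigl(m_t(x_t)+m_t(y_t)\bigr)-m_t(o_t)\ge\lambda\bigl(2f(o_t\mid Z)-f(\{x_t,y_t\}\mid Z_{t-1})\bigr).
\end{equation}
Summing over $t$ gives $\mu-\nu$ on the left. On the right, we use $\sum_tf(o_t\mid Z)\ge1-f(Z)$ and $\sum_tf(\{x_t,y_t\}\mid Z_{t-1})=f(Z)$.
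\end{proof}

\subsubsection{The Gain from the Greedy Steps}
Let $R_t=B_t\cup O_t$, and define
\[
\alpha_t=f(b_t\mid R_{t-1}),\qquad\beta_t=f(o_t\mid R_{t-1}),\qquad\kappa_t=f(\{b_t,o_t\}\mid R_{t-1}),\qquad D_t=D(b_t,o_t\mid R_{t-1}).
\]
These quantities depend only on $\omega$. We have $\kappa_t\le\alpha_t+\beta_t$ and $\sum_t\kappa_t=f(R_n)\ge1$. Put
\[
\Gamma=(1+\eta)\gamma\qquad\text{and}\qquad\Delta=2\Gamma-1.
\]

\begin{lm}\label{lm:compare}
There are random variables $Q_t\ge\max\{G_t,\alpha_t,\beta_t\}$ with $\sum_t\E Q_t\le\Gamma$. Consequently, $0\le\sum_t\E D_t\le\Delta$ and $\sum_t\E\beta_t\ge1-\Gamma$.
\end{lm}
\begin{proof}
Let $W_t=A_t\cup R_t$ and $d_t=\kappa_t-f(\{b_t,o_t\}\mid W_{t-1})\ge0$. The set $W_t$ arises from $W_{t-1}$ by adding $b_t$, $o_t$, and, if $\xi_t=1$, an option of marginal value at most $G_t$. Hence
\[
\sum_t\kappa_t=f(R_n)\le f(W_n)\le\sum_t(\kappa_t-d_t+\xi_tG_t),
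\]
which gives $\sum_t\E d_t\le\eta\gamma$. For $e\in\{b_t,o_t\}$, \eqref{eq:sub} yields
\[
f(e\mid R_{t-1})\le f(e\mid W_{t-1})+d_t\le G_t+d_t.
\]
Thus $Q_t=G_t+d_t$ has the required properties. The consequences follow by summing $0\le D_t\le2Q_t-\kappa_t$ and $\beta_t\ge\kappa_t-Q_t$.
\end{proof}

Let $M=\sum_t\E|\beta_t-\E\beta_t|$ be the total fluctuation of the marginal values of the optimal options. The next two lemmas bound it from above and from below.

\begin{lm}\label{lm:upper}
$M\le\frac\pi2\sqrt{\Gamma\Delta}$.
\end{lm}
\begin{proof}
We apply Proposition~\ref{prop:iso} with $\varphi_t=\beta_t$. If $j\ge t$, then $\beta_t$ does not depend on $\omega_j$. For $t\ge j$, define
\[
R^-_t=(B_t-b_j)\cup O_t,
\]
which does not depend on $\omega_j$. For $t>j$, we have $R_{t-1}=R^-_{t-1}+b_j$, and $b_t$ is the same under $\omega$ and $\omega^j$. Hence Lemma~\ref{lm:swap} gives $|\beta_t(\omega)-\beta_t(\omega^j)|\le D_t(\omega)+D_t(\omega^j)$.

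It remains to bound $L$. Fix $j$. For $t>j$, let $\beta^-_t=f(o_t\mid R^-_{t-1})$ and $\kappa^-_t=f(\{b_t,o_t\}\mid R^-_{t-1})$. By \eqref{eq:sub}, we have $0\le\beta^-_t-\beta_t\le\kappa^-_t-\kappa_t$. Telescoping,
\[
\sum_{t>j}(\beta^-_t-\beta_t)\le f(R^-_n)-f(R^-_j)-f(R_n)+f(R_j)\le f(R_j)-f(R^-_j)\le\alpha_j.
\]
Since $\beta^-_t$ does not depend on $\omega_j$,
\[
|\beta_t(\omega)-\beta_t(\omega^j)|\le\bigl(\beta^-_t-\beta_t(\omega)\bigr)+\bigl(\beta^-_t-\beta_t(\omega^j)\bigr).
\]
Therefore $L\le\sum_j\E\alpha_j\le\Gamma$. The claim now follows from $\sum_t\E D_t\le\Delta$.
\end{proof}

\begin{lm}\label{lm:lower}
$f(Z)\le5\Gamma-2+M$.
\end{lm}
\begin{proof}
Let the mirror run use $-\omega$ and the same bits $\xi_t$. Apply Lemma~\ref{lm:PI} to $X=A\cup B$, $X'=\bar A\cup\bar B$, and $O$. We have $Z\subseteq X\cup X'$ and $f(o_t\mid X)\le G_t\le Q_t$, and similarly for $X'$. Hence
\begin{equation}\label{eq:two}
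f(Z)+1\le2\,\E f(A\cup B)+\sum_t\E\max\{Q_t,\bar Q_t\}.
\end{equation}
At time $t$, the value $f(A_t\cup B_t)$ increases by at most $(1+\xi_t)G_t$. Thus $\E f(A\cup B)\le\Gamma$. Since $Q_t\ge\beta_t$,
\[
\max\{Q_t,\bar Q_t\}\le\max\{\beta_t,\bar\beta_t\}+(Q_t-\beta_t)+(\bar Q_t-\bar\beta_t).
\]
By \eqref{eq:mirror} and Lemma~\ref{lm:compare}, the sum in \eqref{eq:two} is at most
\[
M+2\sum_t\E Q_t-\sum_t\E\beta_t\le M+3\Gamma-1.
\]
Substituting both bounds into \eqref{eq:two} proves the lemma.
\end{proof}

We can now combine the two gains.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Recall that $\Gamma=(1+\Delta)/2$ and $\Delta\ge0$. By Lemmas~\ref{lm:upper} and~\ref{lm:lower} and the inequality $2\sqrt{\Gamma\Delta}\le\Gamma/6+6\Delta$,
\[
f(Z)\le\frac12+\frac\pi{48}+\Bigl(\frac52+\frac\pi{48}+\frac{3\pi}2\Bigr)\Delta\le0.566+7.3\Delta.
\]
Hence $2-3f(Z)\ge0.3-22\Delta$. By \eqref{eq:basic} and Lemma~\ref{lm:cand},
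\[
\ALG\ge(1-\eta)\bigl(1-\ALG+\lambda(0.3-22\Delta)\bigr)+\eta\gamma.
\]
We rearrange this using $\gamma-\frac12=\frac{\Delta-\eta}{2(1+\eta)}$ and $(1-\eta)\lambda=\frac{\eta}{44(1+\eta)}$:
\[
(2-\eta)\Bigl(\ALG-\frac12\Bigr)\ge\frac{\eta\,(0.3-22\Delta)}{44(1+\eta)}+\frac{\eta\,(\Delta-\eta)}{2(1+\eta)}=\frac{\eta}{2(1+\eta)}\Bigl(\frac3{220}-\eta\Bigr).
\]
For $\eta=0.007$, this gives $\ALG\ge\frac12+1.1\cdot10^{-5}$. Replacing the exact values $m_t(e)$ by polynomial-time estimates costs at most $10^{-6}$, as shown in Appendix~\ref{app:poly}.
\end{proof}

\section{Applications}\label{sec:app}

\subsection*{Welfare Maximization with Gross Substitutes}
Items arrive online, and each must be given at once to one of several buyers. Buyer $i$ has a monotone gross substitutes valuation $v_i$ with $v_i(\emptyset)=0$. Let $P_t$ consist of the pairs $(t,i)$, and let $f(X)=\sum_iv_i(\{t:(t,i)\in X\})$. Each $v_i$ is \Mn-concave \citep{FY03}, and hence so is $f$.

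\begin{coro}
Online welfare maximization with monotone gross substitutes valuations has a polynomial-time $0.50001$-competitive algorithm.
\end{coro}

\subsection*{Constraints with Free Disposal}
Suppose that the objective $u$ is \Mn-concave but not monotone, and may take the value $-\infty$. We allow the algorithm to discard, permanently, options that it selected earlier. The function $f(X)=\max\{u(Y):Y\subseteq X\}$ is monotone. It is the convolution of $u$ with the zero function, so it is \Mn-concave, and it can be evaluated in polynomial time \citep[Chapters~6 and~10]{M03}.

Run Algorithm~2 on $f$. Give the $k$th revealed option the weight $2^{-k}$, which defines a UM weight $w$, and keep only $H_t=C^w(A_t)$. By Theorem~\ref{thm:BIK}, PI gives $H_t=C^w(H_{t-1}+a_t)$, so a discarded option is never needed again. LAD gives $|H_t|\ge|H_{t-1}|$, so at most one option is discarded per request. Since $u(H_n)=f(A)$, we obtain the following.

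\begin{coro}
For every \Mn-concave objective, there is a polynomial-time $0.50001$-competitive algorithm with free disposal that discards at most one option per request.
\end{coro}

This covers \emph{weighted} online matroid intersection with free disposal, where $u$ is additive on the independent sets and $-\infty$ elsewhere. It also covers the online assignment of students to schools with soft quotas or overlapping reserves, using the \Mn-concave utilities described by \citet[Section~5]{BIK25}.

\section{Conclusion}\label{sec:conclusion}
We showed that the ratio $1/2$ is not optimal for online allocation under gross substitutes, in contrast to the situation for polynomial-time algorithms with general submodular objectives. PI forces marginal values to fluctuate when the ratio is near $1/2$, and LAD converts these fluctuations into slack.

The optimal ratios remain open. They lie between $0.508$ and $1-1/e$ for matroid intersection, and between $0.50001$ and $1-1/e$ for \Mn-concave objectives. The smaller constant comes from taking greedy steps only rarely, so an analogue of Lemma~\ref{lm:chain} for general objectives would probably improve it. It would also be interesting to know whether the integral problem is strictly harder than the fractional one for matroids.

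\begin{thebibliography}{99}\small
\bibitem[Aggarwal et~al.(2011)]{AGKM11} G.~Aggarwal, G.~Goel, C.~Karande, and A.~Mehta. Online vertex-weighted bipartite matching and single-bid budgeted allocations. In \emph{SODA}, 2011.
\bibitem[Aizerman and Malishevski(1981)]{AM81} M.~Aizerman and A.~Malishevski. General theory of best variants choice: Some aspects. \emph{IEEE Transactions on Automatic Control}, 26, 1981.
\bibitem[Ausubel and Milgrom(2002)]{AM02} L.~Ausubel and P.~Milgrom. Ascending auctions with package bidding. \emph{Frontiers of Theoretical Economics}, 1, 2002.
\bibitem[Bando et~al.(2025)]{BIK25} K.~Bando, K.~Imamura, and Y.~Kawase. Properties of path-independent choice correspondences and their applications to efficient and stable matchings. arXiv preprint, February 2025.
\bibitem[Ben~Efraim and Lust-Piquard(2008)]{BL08} L.~Ben~Efraim and F.~Lust-Piquard. Poincar\'e type inequalities on the discrete cube and in the CAR algebra. \emph{Probability Theory and Related Fields}, 141, 2008.
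\bibitem[Blanc and Charikar(2021)]{BC21} G.~Blanc and M.~Charikar. Multiway online correlated selection. In \emph{FOCS}, 2021.
\bibitem[Buchbinder et~al.(2020)]{BFFG20} N.~Buchbinder, M.~Feldman, Y.~Filmus, and M.~Garg. Online submodular maximization: Beating 1/2 made simple. \emph{Mathematical Programming}, 183, 2020.
\bibitem[Fahrbach et~al.(2022)]{FHTZ22} M.~Fahrbach, Z.~Huang, R.~Tao, and M.~Zadimoghaddam. Edge-weighted online bipartite matching. \emph{Journal of the ACM}, 69, 2022.
\bibitem[Feldman et~al.(2009)]{FKMMP09} J.~Feldman, N.~Korula, V.~Mirrokni, S.~Muthukrishnan, and M.~P\'al. Online ad assignment with free disposal. In \emph{WINE}, 2009.
\bibitem[Fisher et~al.(1978)]{FNW78} M.~Fisher, G.~Nemhauser, and L.~Wolsey. An analysis of approximations for maximizing submodular set functions II. \emph{Mathematical Programming Study}, 8, 1978.
\bibitem[Fujishige and Yang(2003)]{FY03} S.~Fujishige and Z.~Yang. A note on Kelso and Crawford's gross substitutes condition. \emph{Mathematics of Operations Research}, 28, 2003.
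\bibitem[Guruganesh and Singla(2017)]{GS17} G.~Guruganesh and S.~Singla. Online matroid intersection: Beating half for random arrival. In \emph{IPCO}, 2017.
\bibitem[Hathcock et~al.(2024)]{HJPSZ24} D.~Hathcock, B.~Jin, K.~Patton, S.~Sarkar, and M.~Zlatin. The online submodular assignment problem. In \emph{FOCS}, 2024.
\bibitem[Kapralov et~al.(2013)]{KPV13} M.~Kapralov, I.~Post, and J.~Vondr\'ak. Online submodular welfare maximization: Greedy is optimal. In \emph{SODA}, 2013.
\bibitem[Karp et~al.(1990)]{KVV90} R.~Karp, U.~Vazirani, and V.~Vazirani. An optimal algorithm for on-line bipartite matching. In \emph{STOC}, 1990.
\bibitem[Kelso and Crawford(1982)]{KC82} A.~Kelso and V.~Crawford. Job matching, coalition formation, and gross substitutes. \emph{Econometrica}, 50, 1982.
\bibitem[Khot et~al.(2018)]{KMS18} S.~Khot, D.~Minzer, and M.~Safra. On monotonicity testing and Boolean isoperimetric-type theorems. \emph{SIAM Journal on Computing}, 47, 2018.
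\bibitem[Korula et~al.(2018)]{KMZ18} N.~Korula, V.~Mirrokni, and M.~Zadimoghaddam. Online submodular welfare maximization: Greedy beats 1/2 in random order. \emph{SIAM Journal on Computing}, 47, 2018.
\bibitem[Lehmann et~al.(2006)]{LLN06} B.~Lehmann, D.~Lehmann, and N.~Nisan. Combinatorial auctions with decreasing marginal utilities. \emph{Games and Economic Behavior}, 55, 2006.
\bibitem[Margulis(1974)]{Mar74} G.~Margulis. Probabilistic characteristics of graphs with large connectivity. \emph{Problemy Peredachi Informatsii}, 10, 1974.
\bibitem[Murota(2003)]{M03} K.~Murota. \emph{Discrete Convex Analysis}. SIAM, 2003.
\bibitem[Murota(2018)]{M18} K.~Murota. Multiple exchange property for \Mn-concave functions and valuated matroids. \emph{Mathematics of Operations Research}, 43, 2018.
\bibitem[Reijnierse et~al.(2002)]{RGP02} H.~Reijnierse, A.~van Gellekom, and J.~Potters. Verifying gross substitutability. \emph{Economic Theory}, 20, 2002.
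\bibitem[Talagrand(1993)]{Tal93} M.~Talagrand. Isoperimetry, logarithmic Sobolev inequalities on the discrete cube, and Margulis' graph connectivity theorem. \emph{Geometric and Functional Analysis}, 3, 1993.
\end{thebibliography}

\appendix
\section{Proof of Proposition~\ref{prop:iso}}\label{app:iso}
We first treat a single function.

\begin{lm}\label{lm:poincare}
Let $\varphi\colon\{-1,1\}^n\to\R$ and $\delta_1,\dots,\delta_n\colon\{-1,1\}^n\to[0,\infty)$ satisfy $|\varphi(\omega)-\varphi(\omega^j)|\le\delta_j(\omega)+\delta_j(\omega^j)$ for all $j$ and $\omega$. Then
\[
\E|\varphi-\E\varphi|\le\frac\pi2\,\E\Bigl(\sum_j\delta_j^2\Bigr)^{1/2}.
\]
\end{lm}
\begin{proof}
Let $\psi$ be the sign of $\varphi-\E\varphi$. Identify $\varphi$ and $\psi$ with their multilinear extensions, whose coefficients are $\hat\varphi(S)$ and $\hat\psi(S)$. Since $\int_0^1|S|\,\tau^{|S|-1}d\tau=1$ for $S\ne\emptyset$,
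\[
\E|\varphi-\E\varphi|=\sum_{S\ne\emptyset}\hat\varphi(S)\hat\psi(S)=\int_0^1\sum_j\E\bigl[\partial_j\varphi(\omega)\,\partial_j\psi(\tau\omega)\bigr]\,d\tau.
\]
We have $|\partial_j\varphi(\omega)|=\frac12|\varphi(\omega)-\varphi(\omega^j)|$, and $\partial_j\psi(\tau\omega)$ does not depend on $\omega_j$. Hence the $j$th summand is at most $\E\bigl[\delta_j(\omega)\,|\partial_j\psi(\tau\omega)|\bigr]$.

Fix $\omega$ and $\tau\in[0,1)$. Let $\zeta\in\{-1,1\}^n$ have independent coordinates with $\E\zeta_j=\tau\omega_j$. The variables $\chi_j=(\zeta_j-\tau\omega_j)/\sqrt{1-\tau^2}$ are orthonormal, and multilinearity gives
\[
\E_\zeta[\psi(\zeta)\chi_j]=\sqrt{1-\tau^2}\,\partial_j\psi(\tau\omega).
\]
Since $|\psi|\le1$, Bessel's inequality yields $\sum_j(\partial_j\psi(\tau\omega))^2\le1/(1-\tau^2)$. The lemma follows from the Cauchy--Schwarz inequality and $\int_0^1(1-\tau^2)^{-1/2}d\tau=\pi/2$.
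\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:iso}]
Define
\[
\delta_{t,j}(\omega)=|\varphi_t(\omega)-\varphi_t(\omega^j)|\cdot\frac{D_t(\omega)}{D_t(\omega)+D_t(\omega^j)},
\]
with $\delta_{t,j}(\omega)=0$ if the denominator is zero. By assumption, $\delta_{t,j}\le D_t$ and
\[
\delta_{t,j}(\omega)+\delta_{t,j}(\omega^j)=|\varphi_t(\omega)-\varphi_t(\omega^j)|.
\]
In particular, $\sum_{t,j}\E\delta_{t,j}=L$. Lemma~\ref{lm:poincare} and the Cauchy--Schwarz inequality give
\[
\sum_t\E|\varphi_t-\E\varphi_t|\le\frac\pi2\sum_t\E\Bigl(D_t\sum_j\delta_{t,j}\Bigr)^{1/2}\le\frac\pi2\sqrt{L\sum_t\E D_t}.\qedhere
\]
\end{proof}

\section{Running Algorithm 2 in Polynomial Time}\label{app:poly}
At time $t$, the candidates of all earlier requests are already fixed. We simulate $N_t=10^{12}\,t^4|P_t|^2$ independent runs on $P_1,\dots,P_{t-1}$ with these candidates and fresh coins. Let $\tilde m_t(e)$ be the average of $f(e\mid A_{t-1})$ over the simulations, and use $\tilde m_t$ in place of $m_t$ in the score. This takes polynomial time.

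Condition on all simulations. The candidates are then deterministic, and the actual coins $\omega_t$ and $\xi_t$ remain independent. Let $m_t(e)$ be the conditional expectation of $f(e\mid A_{t-1})$, and let $\varepsilon_t=\max_{e\in P_t}|\tilde m_t(e)-m_t(e)|$. The rule for choosing candidates was used only in Lemma~\ref{lm:cand}. Inequality~\eqref{eq:score} now holds for $\tilde m_t$, and hence for $m_t$ with an error of at most $2\varepsilon_t$. As $2(1-\eta)/(2-\eta)\le1$, the final calculation shows that the conditional expectation of $f(A)$ is at least
\[
\frac12+1.1\cdot10^{-5}-\sum_t\varepsilon_t.
\]
Finally, $0\le f(e\mid A_{t-1})\le f(\{e\})\le\OPT=1$, so each sample has variance at most $1/4$. Thus
\[
\E\varepsilon_t\le\frac{|P_t|}{2\sqrt{N_t}}=\frac{10^{-6}}{2t^2},
\]
and $\sum_t\E\varepsilon_t<10^{-6}$. Therefore $\ALG\ge0.50001\cdot\OPT$.

\end{document}
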